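\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{rmk}{Remark}
\newtheorem*{rmks}{Remarks}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\wt}{wt}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Kb}{\bar{K}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}

\title{A uniform open image theorem for integer points on products of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the uniform open image theorem of Cadoret and Tamagawa from curves to the integer points of a product of any number of punctured lines. For an $\ell$-adic local system with semisimple geometric monodromy on such a product, the Galois images at integer points form finitely many conjugacy classes, and they are open outside a proper closed subset.

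The proof rests on a two-variable analogue of Siegel's theorem for covers of a product of two lines. As a second application we show that, under a condition on ramification at infinity, the pairs of integers at which a Galois extension of $\Q(T)$ specializes to the same number field of full degree lie on finitely many curves.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth geometrically connected variety over a number field $K$, and let $\rho:\pi_1(X)\rightarrow \GL_b(\Z_\ell)$ be a continuous representation. Write $G$ for its image and $\Delta$ for the image of $\pi_1(X_{\Kb})$. A point $a\in X(K)$ gives a representation of $\Gal(\Kb/K)$, whose image $G_a\subset G$ is well defined up to conjugation. On a curve, the variation of $G_a$ is described by the following result.

\begin{theorem}[\cite{CT}, Theorem 1.1]\label{ct}
Assume that $X$ is a curve and that the Lie algebra of $\Delta$ is perfect. Then there is a constant $B$ such that $[G:G_a]\leq B$ for all but finitely many $a\in X(K)$.
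\end{theorem}

A compact $\ell$-adic Lie group has finitely many open subgroups of each index. So the groups $G_a$ fall into finitely many conjugacy classes, and every invariant of the Galois image is uniformly bounded in the family. The uniform boundedness of $\ell$-primary torsion in one-parameter families of abelian varieties is one instance.

An analogue is expected when $\dim X\geq 2$. This is an open problem, closely tied to the Bombieri--Lang conjecture, and it is open already for $X=U\times U$ with $U\subset \A^1$. There it asks for which pairs $(s,t)$ the Galois representations at $s$ and at $t$ are related. Theorem \ref{ct} applies on each line $\{s\}\times U$, but both the constant and the exceptional set then depend on $s$.

In this article we solve the problem for the integer points of a product of punctured lines, in every dimension.

\subsection{Main result}

Let $d=[K:\Q]$. Fix an absolute value $|\cdot|$ on $\Kb$ extending the usual archimedean or $p$-adic absolute value of $\Q$, and fix $\varepsilon>0$. We write $h$ for the absolute logarithmic Weil height.

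\begin{defn}
An element $t\in K$ is \textbf{$\varepsilon$-large} if $\log\max\{1,|t|\}\geq \varepsilon h(t)$. A point of $K^r$ is $\varepsilon$-large if all its coordinates are.
\end{defn}

For an archimedean absolute value, every point of $\Z^r$ is $1$-large, and a reduced fraction $p/q$ with $|q|\leq |p|^{1-\varepsilon}$ is $\varepsilon$-large.

\begin{theorem}\label{main}
Let $U_1,\ldots,U_r$ be dense open subsets of $\A^1_K$ and let $X=U_1\times\cdots\times U_r$. Let $\rho:\pi_1(X)\rightarrow\GL_b(\Z_\ell)$ be a continuous representation such that the Lie algebra of $\Delta$ is semisimple. Then, as $a$ ranges over the $\varepsilon$-large points of $X(K)$:
\begin{enumerate}
\item the groups $G_a$ fall into finitely many conjugacy classes of subgroups of $G$;
\item the points $a$ for which $G_a$ is not open in $G$ are not Zariski dense in $X$.
\end{enumerate}
\end{theorem}

\begin{rmks}
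1. By Deligne's semisimplicity theorem \cite[\S4.2]{De}, the hypothesis holds for the cohomology, modulo torsion, of every smooth projective family over $X$. Nothing is assumed about the reduction of the family at infinity or about the relative sizes of the coordinates of $a$.

2. We do not obtain the statement for all of $X(K)$, since our method needs the coordinates of $a$ to be large at a common place. The proof is not effective.
\end{rmks}

\subsection{Towards Siegel's theorem in two variables}

Let $\pi:Z\rightarrow U_1\times U_2$ be a finite \'etale cover over $K$, and let $s,t$ be the two coordinates. The inertia groups along $s=\infty$ and $t=\infty$ together give an action of $\widehat{\Z}^2$ on a geometric fiber of $\pi$; see \S\ref{section:setting}. We write $k(Z)$ for the size of its largest orbit. Over $\mathbb{C}$, this is the largest degree of a connected component of the cover above the region $|s|,|t|>R$, for large $R$.

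The Diophantine input for Theorem \ref{main} is the following.

\begin{theorem}\label{siegel}
Let $\pi:Z\rightarrow U_1\times U_2$ be finite \'etale of degree $n$, with $Z$ geometrically connected. Assume that
\begin{equation}\label{eq:hyp}
\frac{k(Z)}{n}<\frac{2\varepsilon^2}{9d^2}.
\end{equation}
Then the $\varepsilon$-large points of $\pi(Z(K))$ are not Zariski dense in $U_1\times U_2$. In particular, if $K=\Q$ and $n>\frac92k(Z)$, then $\pi(Z(\Q))\cap\Z^2$ lies on finitely many curves.
\end{theorem}

In one variable, Siegel's theorem says that only finitely many integers lift to rational points of a geometrically connected cover of the line with at least three points above $\infty$. Its extensions to surfaces by Corvaja--Zannier \cite{CZ04} and Levin \cite{Le} need a divisor at infinity with several components. In Theorem \ref{siegel} there may be just two, one above $s=\infty$ and one above $t=\infty$.

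When $h(s)$ and $h(t)$ are comparable, the theorem follows from the Subspace Theorem by the filtration method of Corvaja and Zannier \cite{CZ02,CZ04}, applied at a point as in the work of McKinnon and Roth \cite{MR}. We claim no novelty for that case.

The new case is $h(t)/h(s)\rightarrow\infty$. One would like to treat it as an approximation problem on the curve above $\{s\}\times U_2$. But the targets then lie in number fields that vary with $s$, so Vojta's theorem on moving targets \cite{Vo} does not apply. Instead we regard $s$ and $t$ as two approximations of very different heights, as in the Thue--Siegel principle \cite{Bo}, and apply Roth's method to many such pairs at once. The use of the law of large numbers on a tensor product of filtered spaces follows Faltings and W\"ustholz \cite{FW}.

Theorem \ref{siegel} also bears on the isomorphism problem for parametric families of number fields. For a finite Galois extension $F/\Q(T)$ and an integer $s$ that is not a branch point, let $F_s\subset\bar{\Q}$ be the residue field above $T=s$.

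\begin{theorem}\label{fields}
Let $F$ and $F'$ be Galois extensions of $\Q(T)$ of the same finite degree $D$, with ramification indices $e$ and $e'$ at $T=\infty$. Let $\Gamma=\Gal(F\bar{\Q}/\bar{\Q}(T))$, and assume that $|\Gamma|>\frac92ee'$. Then the pairs $(s,t)\in\Z^2$ with $F_s=F'_t$ and $[F_s:\Q]=D$ lie on finitely many curves.
\end{theorem}

This problem has been solved for particular families, such as the simplest cubic fields; see \cite{Ho}. For general covers, Dvornicich and Zannier \cite{DZ} showed that the first $N$ integers give $\gg N/\log N$ distinct fields. Bilu and Luca \cite{BL} improved this by a power of $\log N$, and Corvaja and Zannier \cite{CZ03} obtained $\gg N$ when at least three points lie above $\infty$. When $|\Gamma|>\frac92e^2$ we obtain $N+O(\sqrt N)$; see Corollary \ref{count}.

\subsection{Outline of the paper}

Section \ref{section:background} states the results from Diophantine approximation that we use. In Section \ref{section:corner} we expand the functions on $Z$ at the point $(\infty,\infty)$ and estimate their average order of vanishing. Sections \ref{section:comparable} and \ref{section:separated} treat the two ranges of heights. In Section \ref{section:together} we deduce Theorems \ref{siegel} and \ref{fields} and give examples. Theorem \ref{main} is proved in Section \ref{section:open}.

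\section{Background on Diophantine approximation}\label{section:background}

For a place $\nu$ of a number field $E$, the absolute value $|\cdot|_\nu$ extends the usual one on $\Q$, and we put $n_\nu=[E_\nu:\Q_\nu]/[E:\Q]$. The height of a polynomial is the projective height of its coefficients. Liouville's inequality says that $\log|z|\geq-d\,h(z)$ for $z\in K^\times$.

We need three further results. The first is the Subspace Theorem for a single place.

\begin{theorem}[Schmidt, Schlickewei; see \cite{BG}, \S7.2]\label{subspace}
Let $\lambda_1,\ldots,\lambda_N$ be linearly independent linear forms in $N$ variables over $\Kb$, and let $\eta>0$. The points $z\in\PP^{N-1}(K)$ with
\[
\frac1d\sum_{i=1}^N\log\frac{|\lambda_i(z)|}{\max_j|z_j|}<-(N+\eta)h(z)
\]
lie in finitely many hyperplanes defined over $K$.
\end{theorem}

The \emph{index} of a nonzero polynomial $\Phi$ at $\xi$, with respect to $(D_1,\ldots,D_q)$, is the least value of $\sum_i\gamma_i/D_i$ over the monomials $(x-\xi)^\gamma$ occurring in its Taylor expansion.

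\begin{theorem}[Roth's lemma; \cite{BG}, Lemma 6.3.7]\label{roth}
Let $0\neq \Phi\in\Kb[x_1,\ldots,x_q]$ have degree at most $D_i$ in $x_i$, where $D_i\geq1$. Let $\xi\in\Kb^q$ and $0<\sigma\leq1/2$. Assume that $D_{i+1}\leq\sigma D_i$ for $i<q$, and that
\[
\min_iD_ih(\xi_i)\geq\sigma^{-1}\bigl(h(\Phi)+4qD_1\bigr).
\]
Then the index of $\Phi$ at $\xi$ is at most $2q\,\sigma^{1/2^{q-1}}$.
\end{theorem}

The last is the quantitative Eisenstein theorem of Dwork, Robba, Schmidt and van der Poorten, in a weak form of the version of Bilu and Borichev.

\begin{theorem}[\cite{BB}, Theorem 1.2 and \S6]\label{eisenstein}
Let $E$ be a number field, let $f\in E[X,u]$ be separable in $u$, and let $\sum_j a_jX^j\in\Kb[[X]]$ be a root of $f$. There are real numbers $A_\nu\geq1$, indexed by the places of $E$ and almost all equal to $1$, such that
\[
|a_j|_\nu\leq A_\nu^{j+1}\quad(j\geq0),\qquad \sum_\nu n_\nu\log A_\nu\leq c\,(h(f)+1).
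\]
The first inequality holds for every extension of $\nu$ to $\Kb$, and $c$ depends only on the degree of $f$.
\end{theorem}

\section{Algebraic functions at the corner}\label{section:corner}

From here until the end of Section \ref{section:separated}, we fix a cover $Z$ as in Theorem \ref{siegel}, satisfying \eqref{eq:hyp}. We put $x=1/s$ and $y=1/t$.

\subsection{Setting}\label{section:setting}

The functions on $Z$ can be written in terms of algebraic functions of one variable.

\begin{lemma}\label{coordinates}
There are a number field $E\supset K$, monic separable polynomials $f_1\in E[x][u]$ and $f_2\in E[y][u]$, a polynomial $W\in E[x,y,u_1,u_2]$, and a monic polynomial $P\in K[x,y][w]$ of degree $n$, such that:
\begin{enumerate}
\item $P$ is irreducible over $\Kb$, and $K(Z)=K(x,y)[w]/(P)$;
\item in every extension of $\Kb(x,y)$ in which $f_1$ and $f_2$ split, $P$ splits as well, and each of its roots has the form $W(x,y,u_1,u_2)$ with $u_i$ a root of $f_i$.
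\end{enumerate}
\end{lemma}

\begin{proof}
In characteristic zero the geometric fundamental group of a product is the product of those of the factors. Hence $Z_{\Kb}$ is dominated by $Y_1\times Y_2$, for connected Galois covers $Y_i\rightarrow U_{i,\Kb}$. Choose primitive elements $u_1$ of $\Kb(Y_1)$ and $u_2$ of $\Kb(Y_2)$, integral over $\Kb[x]$ and $\Kb[y]$ respectively. Let $f_1,f_2$ be their minimal polynomials.

Let $w$ be a primitive element of $K(Z)$ over $K(x,y)$. After multiplying it by a nonzero element of $K[x,y]$, we have $w=W(x,y,u_1,u_2)$ for a polynomial $W$ over $\Kb$. Then $w$ is integral over $K[x,y]$. Its minimal polynomial $P$ is irreducible over $\Kb$ because $Z$ is geometrically irreducible. The field $\Kb(x,y,u_1,u_2)$ is Galois over $\Kb(x,y)$, which gives (2). Finally, we take $E$ to contain all the coefficients involved.
\end{proof}

Let $\mathcal{F}_e$ be the fraction field of $\Kb[[x^{1/e},y^{1/e}]]$, let $\mathcal{F}=\bigcup_e\mathcal{F}_e$, and let
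\[
I=\Gal(\mathcal{F}/\mathcal{F}_1)\simeq\widehat{\Z}^2.
\]
By Puiseux's theorem and Lemma \ref{coordinates}, the $n$ points of $Z$ above $(1/x,1/y)$ are defined over $\mathcal{F}$. The integer $k=k(Z)$ is, by definition, the size of the largest $I$-orbit on these points. Neither the lemma nor this definition uses \eqref{eq:hyp}.

After enlarging $E$, we may fix $e$ such that all roots of $P$ lie in $E[[x^{1/e},y^{1/e}]]$. Apply Theorem \ref{eisenstein} to $f_i(X^e,u)$. We obtain real numbers $B_\nu\geq1$, almost all equal to $1$, such that for every root $\omega$ of $P$, every $0\leq c<n$ and every place $\nu$ of $E$,
\begin{equation}\label{eq:coeff}
\bigl|\text{coefficient of }x^{\alpha_1}y^{\alpha_2}\text{ in }\omega^c\bigr|_\nu\leq B_\nu^{1+\alpha_1+\alpha_2}.
\end{equation}
In particular these series converge near the origin for $|\cdot|$.

\subsection{Orders of vanishing}

Put $\tau_0=\sqrt{2n/k}$. Condition \eqref{eq:hyp} says that $\frac23\tau_0>2d/\varepsilon$. We fix real numbers $\tau$ and $\mu$ with
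\begin{equation}\label{eq:tau}
\frac{2d}{\varepsilon}<\tau<\mu<\frac23\tau_0 .
\end{equation}

For positive integers $L_1,L_2$, let $V(L_1,L_2)$ be the $E$-vector space with basis
\[
x^ay^{a'}w^c\qquad(0\leq a<L_1,\quad 0\leq a'<L_2,\quad 0\leq c<n).
\]
Give $x^{\alpha_1}y^{\alpha_2}$ the weight $\alpha_1/L_1+\alpha_2/L_2$. Once a root $\omega$ of $P$ is fixed, we define the \textbf{weight} $\wt(Q)$ of a nonzero $Q\in V(L_1,L_2)$ to be the least weight of a monomial occurring in $Q(x,y,\omega)$. This series is nonzero because $P$ is irreducible over $E$.

\begin{lemma}\label{weights}
There is an integer $L_0$ with the following property. For every root $\omega$ and all $L_1,L_2\geq L_0$, the space $V(L_1,L_2)$ has a basis $Q_1,\ldots,Q_N$, where $N=nL_1L_2$, such that
\[
\frac1N\sum_{i=1}^N\min\{\wt(Q_i),\tau_0\}\geq\mu .
\]
\end{lemma}

\begin{proof}
Let $\Lambda\subset\frac1e\Z^2$ be the group generated by $\Z^2$ and the exponents occurring in $\omega$. The stabilizer of $\omega$ in $I$ is the annihilator of $\Lambda/\Z^2$. Hence $[\Lambda:\Z^2]\leq k$.

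Order the exponents by weight, breaking ties lexicographically. By Gaussian elimination there is a basis $Q_1,\ldots,Q_N$ such that the series $Q_i(x,y,\omega)$ have distinct least exponents. These exponents lie in $\Lambda$ and have nonnegative coordinates.

Let $\theta\geq0$, and consider the points of one coset of $\Z^2$ that lie in the closed positive quadrant and have weight at most $\theta$. The unit squares having these points as lower left corners have disjoint interiors. They lie in the triangle where the weight is at most $\theta+2/L_0$, whose area is $\frac12L_1L_2(\theta+2/L_0)^2$. So the proportion of indices $i$ with $\wt(Q_i)\leq\theta$ is at most $(\theta+2/L_0)^2/\tau_0^2$. The average in the statement is therefore at least
\[
\int_0^{\tau_0}\Bigl(1-\frac{(\theta+2/L_0)^2}{\tau_0^2}\Bigr)\,d\theta ,
\]
which tends to $\frac23\tau_0$ as $L_0\rightarrow\infty$.
\end{proof}

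\subsection{Admissible sequences}

\begin{defn}\label{admissible}
An infinite sequence of $\varepsilon$-large points $(s,t)\in(K^\times)^2$ is \textbf{admissible} if there is a root $\omega$ of $P$ such that the following hold.
\begin{enumerate}
\item Every algebraic curve in the plane contains only finitely many terms.
\item For each term, $f_1(1/s,u)$, $f_2(1/t,u)$ and $P(1/s,1/t,w)$ have simple roots.
\item For each term, and for some choice of $e$-th roots of $s$ and $t$, the series $\omega(1/s,1/t)$ converges for $|\cdot|$ to an element of $K$.
\end{enumerate}
\end{defn}

By (1) and Northcott's theorem, $h(s)$ and $h(t)$ tend to infinity along such a sequence. Since the terms are $\varepsilon$-large, all but finitely many of them satisfy
\begin{equation}\label{eq:small}
|1/s|\leq \exp(-\varepsilon h(s)),\qquad|1/t|\leq \exp(-\varepsilon h(t)).
\end{equation}

\section{Points with comparable heights}\label{section:comparable}

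\begin{prop}\label{comparable}
There is no admissible sequence along which $h(t)/h(s)$ tends to a finite limit $\varrho\geq1$.
\end{prop}

\begin{proof}
Suppose that there is one. Let $L_2\geq L_0$ be a large integer and let $L_1=\lceil\varrho L_2\rceil+1$. For a term $(s,t)$, put $H=L_2h(t)$. After discarding finitely many terms, we have \eqref{eq:small} and
\[
H\leq L_1h(s)\leq(1+3/L_2)H .
\]
Let $w_0=\omega(1/s,1/t)\in K$. As a root of $P(1/s,1/t,w)$, it has height $O(h(t))$. Let $z\in\PP^{N-1}(K)$ be the point whose coordinates are the values of the monomial basis of $V(L_1,L_2)$ at $(1/s,1/t,w_0)$. One coordinate is $1$, and
\begin{equation}\label{eq:heightz}
h(z)\leq L_1h(s)+L_2h(t)+nh(w_0)\leq(2+C/L_2)H,
\end{equation}
where $C$ depends only on $P$.

The basis $Q_1,\ldots,Q_N$ of Lemma \ref{weights} gives independent linear forms $\lambda_i$ such that $\lambda_i(z)$ is the value of the series $Q_i(x,y,\omega)$ at $(1/s,1/t)$. This series is a finite sum of monomials of weight at least $\wt(Q_i)$, each multiplied by a convergent series. By \eqref{eq:small}, a monomial of weight $\theta$ has absolute value at most $\exp(-\varepsilon\theta H)$ at $(1/s,1/t)$. Hence, along the sequence,
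\[
\frac1d\sum_{i=1}^N\log\frac{|\lambda_i(z)|}{\max_j|z_j|}\leq-\frac{\varepsilon\mu}{d}NH+O(1).
\]

By \eqref{eq:tau} we may choose $L_2$ so that $2+C/L_2<\varepsilon\mu/d$. In view of \eqref{eq:heightz}, Theorem \ref{subspace} then applies, with some $\eta>0$, to all but finitely many terms. So there is a nonzero $Q\in V(L_1,L_2)$ with $Q(1/s,1/t,w_0)=0$ for infinitely many terms. The resultant of $P$ and $Q$ with respect to $w$ is a nonzero polynomial, and it vanishes at the corresponding points $(1/s,1/t)$. This contradicts Definition \ref{admissible}(1).
\end{proof}

\section{Points with separated heights}\label{section:separated}

\begin{prop}\label{separated}
There is no admissible sequence along which $h(t)/h(s)$ tends to infinity.
\end{prop}

The proof occupies this section. Suppose that there is such a sequence, with root $\omega$.

\subsection{Choice of parameters}

Fix an integer $m$ with
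\begin{equation}\label{eq:m}
\frac{\tau_0^2}{m(\mu-\tau)^2}\leq\frac1{2[E:\Q]} .
\end{equation}
We will later choose a small $\delta\in(0,1)$, and then a large $R\geq L_0$. In this section the letter $C$ and the implied constants may depend on all the data fixed so far, including $m$. They do not depend on $\delta$, on $R$, or on the choices made in the next paragraph.

Both $h(s)$ and $h(t)/h(s)$ tend to infinity. So we can choose terms $(s_1,t_1),\ldots,(s_m,t_m)$ such that, on writing
\[
\xi=(\xi_1,\ldots,\xi_{2m})=(1/s_1,1/t_1,\ldots,1/s_m,1/t_m),\qquad h_i=h(\xi_i),
\]
we have $h_1\geq R$ and $h_{i+1}\geq Rh_i$ for all $i<2m$. Put $H=Rh_{2m}$ and $L_i=\lceil H/h_i\rceil$. Then $L_i\geq R$, and
\begin{equation}\label{eq:L}
H\leq L_ih_i\leq\Bigl(1+\frac1R\Bigr)H,\qquad h_i\leq\frac HR,\qquad L_1\leq\frac{2H}R,\qquad\frac{L_{i+1}}{L_i}\leq\frac2R .
\end{equation}
We use variables $\mathbf{x}=(x_1,\ldots,x_{2m})$ and $w_1,\ldots,w_m$. The weight of an exponent $\alpha$ is $\wt(\alpha)=\sum_i\alpha_i/L_i$.

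\subsection{The auxiliary polynomial}

For a polynomial $Q(\mathbf{x},w_1,\ldots,w_m)$, put
\[
\widehat Q=Q\bigl(\mathbf{x},\omega(x_1,x_2),\ldots,\omega(x_{2m-1},x_{2m})\bigr).
\]

\begin{lemma}\label{auxiliary}
There is a nonzero polynomial $Q$, of degree less than $L_i$ in $x_i$ and less than $n$ in each $w_j$, such that:
\begin{enumerate}
\item its coefficients are integers of size at most $C^{L_1}$;
\item every exponent occurring in $\widehat Q$ has weight at least $m\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomials over $E$ with these degree bounds form the space
\[
V=\bigotimes_{j=1}^mV(L_{2j-1},L_{2j}),\qquad N:=\dim V=n^m\prod_iL_i .
\]
The bases of Lemma \ref{weights} give a product basis of $V$. Choose one of its elements uniformly at random. The weights of its $m$ factors, truncated at $\tau_0$, are independent random variables with values in $[0,\tau_0]$ and with means at least $\mu$. By Chebyshev's inequality and \eqref{eq:m}, their sum is less than $m\tau$ with probability at most $1/(2[E:\Q])$. Thus the elements of $V$ that satisfy (2) form a subspace of codimension at most $N/(2[E:\Q])$.

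This subspace is defined by the vanishing of the coefficient of $\mathbf{x}^\alpha$ in $\widehat Q$ for each $\alpha$ with $\wt(\alpha)<m\tau$. Select at most $N/(2[E:\Q])$ of these equations that suffice to define it, and write them in the monomial basis of $V$.

The exponents involved satisfy $\sum_i\alpha_i\leq m\tau L_1$. By \eqref{eq:coeff}, after multiplication by a positive integer, the coefficients of the equations are algebraic integers all of whose complex conjugates have size at most $C^{L_1}$. Expand them in a fixed integral basis of $E$. This gives at most $N/2$ equations with coefficients in $\Z$ of size at most $C^{L_1}$. Siegel's lemma provides a nonzero integer solution of size at most $NC^{L_1}$. Since $N\leq C^{L_1}$, the lemma follows.
\end{proof}

\subsection{Vanishing at the rational point}

For each $j$, the number $\omega(\xi_{2j-1},\xi_{2j})\in K$ is a simple root of $P(\xi_{2j-1},\xi_{2j},w)$. So it is the constant term of a unique root
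\[
w_j^*\in K[[x_{2j-1}-\xi_{2j-1},\,x_{2j}-\xi_{2j}]]
\]
of $P(x_{2j-1},x_{2j},w)$. With $Q$ as in Lemma \ref{auxiliary}, write
\[
\varphi=Q(\mathbf{x},w_1^*,\ldots,w_m^*)=\sum_\gamma\varphi_\gamma(\mathbf{x}-\xi)^\gamma,\qquad\varphi_\gamma\in K .
\]

\begin{lemma}\label{heightcoefficient}
If $\wt(\gamma)\leq\delta$, then $h(\varphi_\gamma)\leq2mH+C(\delta+1/R)H$.
\end{lemma}

\begin{proof}
By Definition \ref{admissible}(2), the polynomial $f_1(x_i,u)$ for odd $i$, and $f_2(x_i,u)$ for even $i$, splits over $\Kb[[x_i-\xi_i]]$. By Lemma \ref{coordinates}, there are roots $u_i\in\Kb[[x_i-\xi_i]]$ of these polynomials with
\[
w_j^*=W(x_{2j-1},x_{2j},u_{2j-1},u_{2j}).
\]
Thus $\varphi=Q^*(\mathbf{x},u_1,\ldots,u_{2m})$ for a polynomial $Q^*$ over $E$. It has degree at most $L_i+C$ in $x_i$ and at most $C$ in each $u_i$, and its vector of coefficients has affine height $O(L_1)$.

The series $u_i$ involves only the variable $X=x_i-\xi_i$. It is a root of $f_1(\xi_i+X,u)$ or $f_2(\xi_i+X,u)$, which has fixed degree and height $O(h_i)$. Let $A_{i,\nu}$ be the numbers attached to it by Theorem \ref{eisenstein}, so that $\sum_\nu n_\nu\log A_{i,\nu}\leq Ch_i$.

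Consider a monomial $\prod_ix_i^{a_i}u_i^{b_i}$ of $Q^*$. At a finite place $\nu$, its coefficient of $(\mathbf{x}-\xi)^\gamma$ has absolute value at most
\[
\prod_i\max\{1,|\xi_i|_\nu\}^{L_i+C}A_{i,\nu}^{\gamma_i+C}.
\]
At an infinite place the same bound holds with an extra factor $C^{L_1}$, because $\gamma_i\leq L_i\leq L_1$. There are at most $C^{L_1}$ monomials. Summing over the places gives
\[
h(\varphi_\gamma)\leq\sum_iL_ih_i+C\sum_i(\gamma_i+1)h_i+CL_1 .
\]
By \eqref{eq:L} we have $\sum_i\gamma_ih_i\leq2\delta H$, and the other terms are bounded by \eqref{eq:L} as well.
\end{proof}

\begin{rmk}
This is where it matters that the cover is \'etale over a product. A derivative in $x_i$ costs $O(h_i)$ only. For a general branch curve, a derivative in $x_{2j-1}$ would cost $O(h_{2j})$, which is too much.
\end{rmk}

\begin{lemma}\label{sizecoefficient}
If $R$ is large enough and $\wt(\gamma)\leq\delta$, then
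\[
\log|\varphi_\gamma|\leq-\varepsilon m\tau H+C(\delta+1/R)H .
\]
\end{lemma}

\begin{proof}
We work over the completion of $\Kb$ for $|\cdot|$. There is a constant $c_0>0$, depending only on $e$ and on the absolute value, with the following property. On the disc $|x_i-\xi_i|\leq c_0|\xi_i|$, the binomial series extends the chosen root $\xi_i^{1/e}$ to an analytic function $x_i^{1/e}$ bounded by $(2|\xi_i|)^{1/e}$. Let $\mathcal{D}$ be the product of these discs.

By \eqref{eq:coeff} and \eqref{eq:small}, for large $R$ the series $\omega(x_{2j-1},x_{2j})$ defines an analytic function on $\mathcal{D}$. It is a root of $P$ with the same constant term as $w_j^*$, so it equals $w_j^*$. Hence $\varphi=\widehat Q$ on $\mathcal{D}$.

By \eqref{eq:coeff}, the coefficient of $\mathbf{x}^\alpha$ in $\widehat Q$ has absolute value at most $C^{L_1}B^{\sum_i\alpha_i}$, for a constant $B$. If this coefficient is nonzero, then $\sum_i\alpha_ih_i\geq H\wt(\alpha)\geq m\tau H$. Moreover $\log(4B|\xi_i|)\leq-(\varepsilon-C/R)h_i$, by \eqref{eq:small}. Since $\sum_\alpha2^{-\sum_i\alpha_i}$ converges, we find
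\[
\log\sup_{\mathcal{D}}|\varphi|\leq CL_1-(\varepsilon-C/R)m\tau H\leq-\varepsilon m\tau H+CH/R .
\]

By Cauchy's inequality, $|\varphi_\gamma|\leq\sup_{\mathcal{D}}|\varphi|\cdot\prod_i(c_0|\xi_i|)^{-\gamma_i}$. Liouville's inequality gives $-\log(c_0|\xi_i|)\leq Ch_i$, so the logarithm of the last product is at most $C\delta H$.
\end{proof}

If $\wt(\gamma)\leq\delta$ and $\varphi_\gamma\neq0$, then Liouville's inequality and the last two lemmas give
\[
m(\varepsilon\tau-2d)\leq C(\delta+1/R).
\]
The left side is positive by \eqref{eq:tau}. We now fix $\delta$ so small that this inequality fails for all large $R$. For such $R$,
\begin{equation}\label{eq:vanishing}
\varphi_\gamma=0\qquad\text{whenever }\wt(\gamma)\leq\delta .
\end{equation}

\subsection{Proof of Proposition \ref{separated}}

Since $Z$ is geometrically irreducible, so is $Z^m$. Its function field has the basis $w_1^{c_1}\cdots w_m^{c_m}$, with $0\leq c_j<n$, over $K(\mathbf{x})$. Thus $Q$ is a nonzero element of this field. Let $\Phi\neq0$ be its norm to $K(\mathbf{x})$.

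The norm is the determinant of multiplication by $Q$ in the above basis. Since $P$ is monic and fixed, $\Phi$ is a polynomial with $h(\Phi)\leq CL_1$. For large $R$, its degree in $x_i$ is at most
\[
n^m(L_i+C)\leq D_i:=2n^mL_i .
\]
All roots of $P(x_{2j-1},x_{2j},w)$ are power series at $\xi$, so $\varphi$ divides $\Phi$ in $\Kb[[\mathbf{x}-\xi]]$. By \eqref{eq:vanishing}, the index of $\Phi$ at $\xi$ with respect to $(D_1,\ldots,D_{2m})$ is at least $\delta/(2n^m)$.

On the other hand, \eqref{eq:L} gives
\[
D_{i+1}\leq\frac2RD_i,\qquad D_ih_i\geq H,\qquad h(\Phi)+8mD_1\leq\frac{CH}R .
\]
So, for large $R$, Theorem \ref{roth} applies with $q=2m$ and $\sigma=C/R$. It bounds the index by $4m(C/R)^{1/2^{2m-1}}$. This tends to zero as $R\rightarrow\infty$, whereas $\delta$ and $m$ are fixed. We have reached a contradiction. \qed

\section{Degeneracy of large points and some examples}\label{section:together}

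\subsection{Proofs of Theorems \ref{siegel} and \ref{fields}}

\begin{proof}[Proof of Theorem \ref{siegel}]
Suppose that the $\varepsilon$-large points of $\pi(Z(K))$ are Zariski dense. There are only countably many curves over $\Kb$, so we can choose a sequence of such points satisfying Definition \ref{admissible}(1). After discarding finitely many terms, we have $st\neq0$, and Definition \ref{admissible}(2) holds.

The function $w$ is integral over $K[x,y]$, so it is regular on $Z$ wherever $st\neq0$. A $K$-point of $Z$ above $(s,t)$ therefore gives a root $w_0\in K$ of $P(1/s,1/t,w)$. By \eqref{eq:small}, all the series $\omega$ converge at $(1/s,1/t)$ for all but finitely many terms, and $w_0$ is the value of one of them. On a subsequence it is always the same one, and this subsequence is admissible.

After passing to a further subsequence, and exchanging $U_1$ and $U_2$ if necessary, $h(t)/h(s)$ has a limit in $[1,\infty]$. This contradicts Proposition \ref{comparable} or Proposition \ref{separated}.
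\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
Let $Y\rightarrow U$ and $Y'\rightarrow U'$ be the \'etale covers given by $F$ and $F'$, with Galois groups $\mathcal{G}$ and $\mathcal{G}'$. For an isomorphism $\vartheta:\mathcal{G}\rightarrow\mathcal{G}'$, let $Z_\vartheta$ be the quotient of $Y\times Y'$ by the graph of $\vartheta$.

For a pair $(s,t)$ as in the statement, the specialization maps from $\Gal(\bar{\Q}/\Q)$ to $\mathcal{G}$ and to $\mathcal{G}'$ are surjective and have the same kernel. So they differ by some $\vartheta$, and $(s,t)$ lifts to a rational point of $Z_\vartheta$.

The connected component $Z$ containing this point is geometrically connected. Its degree over $U\times U'$ is at least $|\Gamma|$, because $\Gamma\times\{1\}$ acts freely on the fiber. The group $I$ acts through a quotient of order $ee'$, so $k(Z)\leq ee'$. There are finitely many such components, and Theorem \ref{siegel} applies to each of them.
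\end{proof}

\subsection{Examples}

\subsubsection*{Perfect powers}

Let $n\geq5$, and let $f,g\in\Q[T]$ be nonconstant squarefree polynomials whose degrees are divisible by $n$. The cover $z^n=f(s)g(t)$ has $k(Z)=1$. So the integer pairs $(s,t)$ for which $f(s)g(t)$ is an $n$-th power lie on finitely many curves.

This fails for $n=2$. Indeed, $(s^2-1)(t^2-1)$ is a square whenever $t$ is the value at $s$ of a Chebyshev polynomial of the first kind. Hence the constant $9/2$ in Theorem \ref{siegel} cannot be replaced by a number smaller than $2$. We do not know its best value.

\subsubsection*{Families of number fields}

Take $F=F'$ in Theorem \ref{fields}. The condition $|\Gamma|>\frac92e^2$ is automatic in the following cases.
\begin{enumerate}
\item \emph{$\Gamma$ is the alternating or symmetric group on $q\geq6$ letters.} The order of a permutation is at most $3^{q/3}$, which suffices for $q\geq7$. For $q=6$ it is at most $6$.
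\item \emph{$F/\Q(T)$ is regular and $|\Gamma|\geq5$ is odd.} By the branch cycle argument, a generator of inertia at the rational point $\infty$ is conjugate to its inverse. In a group of odd order this forces $e=1$.
\end{enumerate}

\begin{cor}\label{count}
Let $F/\Q(T)$ be a finite Galois extension with $|\Gamma|>\frac92e^2$. Then the number of distinct fields $F_s$ with $1\leq s\leq N$ is $N+O(\sqrt N)$.
\end{cor}

\begin{proof}
A thin subset of $\Q$ contains $O(\sqrt N)$ of the integers $1,\ldots,N$; see \cite[\S9.7]{Se}. The $s$ for which $F_s$ does not have full degree form a thin set. By Theorem \ref{fields} and its proof, it is enough to show the following. An irreducible curve other than the diagonal contains $O(\sqrt N)$ points of $\{1,\ldots,N\}^2$ that lift to a rational point of some $Z_\vartheta$.

If the equation of the curve has degree at least $2$ in one variable, then the values of the other variable form a thin set, and we are done. An irreducible curve $ast+bs+ct+c'=0$ with $a\neq0$ has finitely many integer points. This leaves the lines.

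On a line, the points that lift form a thin set unless some $Z_\vartheta$ has a rational section over it. If there is a section, the pullbacks of $Y$ to the line by $s$ and by $t$ are isomorphic, so they have the same branch points. Now $F$ has at least two finite branch points, since otherwise $\Gamma$ would be cyclic of order $e$. So the line has the form $t=\alpha s+\beta$, where $s\mapsto\alpha s+\beta$ permutes the finite branch points. This map has finite order and rational coefficients. Hence it is the identity or has $\alpha=-1$. In the second case the line contains only finitely many pairs of positive integers.
\end{proof}

\section{The uniform open image theorem}\label{section:open}

For the sake of an induction we work in a slightly more general setting. A \textbf{marked curve} is a smooth geometrically connected curve $C$ over $K$ with a nonconstant morphism $t:C\rightarrow\A^1$. A point of $C(K)$ is $\varepsilon$-large if its image under $t$ is. We prove Theorem \ref{main} for a product $X=C_1\times\cdots\times C_r$ of marked curves, with markings $t_1,\ldots,t_r$.

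Let $\Delta_i\subset G$ be the image of $\pi_1(C_{i,\Kb})$. These are normal subgroups of $G$. They commute with each other, and their product is $\Delta$. Write $\fg$, $\fd$ and $\fd_i$ for the Lie algebras of $G$, $\Delta$ and $\Delta_i$. Since $\fd$ is semisimple, we have $\fd=\bigoplus_i\fd_i$ with each $\fd_i$ semisimple. Note also that $G_a\Delta=G$ for every $a\in X(K)$. For $M\geq1$, let $G(M)$ be the kernel of reduction modulo $\ell^M$ on $G$.

\subsection{Limits of Galois images}

Call a sequence of points of $X(K)$ \textbf{spread} if no coordinate takes the same value infinitely often and, for $i\neq j$, no curve in $C_i\times C_j$ contains the projections of infinitely many terms. As in \cite{CT}, we study a limit of the corresponding subgroups of $G$.

\begin{prop}\label{spread}
Every spread sequence of $\varepsilon$-large points has a subsequence along which the groups $G_a$ contain a fixed open subgroup of $G$.
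\end{prop}

\begin{proof}
By a diagonal argument we may assume that, for each $M$, the group $G_aG(M)$ is eventually constant along the sequence. Let $J$ be the intersection of these eventual values. It is a closed subgroup with $J\Delta=G$, and for each $M$ we have $G_aG(M)=JG(M)$ for all but finitely many terms.

Suppose first that $J$ is open, say $J\supset G(M_0)$. The group $G(M_0)$ is a finitely generated pro-$\ell$ group, so its Frattini subgroup contains some $G(M)$. For all but finitely many terms, $(G_a\cap G(M_0))\,G(M)=G(M_0)$. Therefore $G_a\supset G(M_0)$, as required.

It remains to rule out that $J$ is not open. Assume that its Lie algebra $\fh$ is different from $\fg$.

\medskip
\emph{Step 1: one coordinate.} The group $G/\prod_{j\neq i}\Delta_j$ is a quotient of $\pi_1(C_i)$, with geometric Lie algebra $\fd_i$. As a compact $\ell$-adic Lie group, it has a faithful linear representation over $\Z_\ell$; see \cite{DDMS}. By Theorem \ref{ct}, the images of all but finitely many of the $G_a$ in this group contain a fixed open subgroup. So the image of $J$ is open, that is,
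\[
\fh+\sum_{j\neq i}\fd_j=\fg .
\]
It follows that $\fh_0:=\fh\cap\fd$ surjects onto each $\fd_i$, and that $\fh_0\neq\fd$. In particular $r\geq2$.

\medskip
\emph{Step 2: two coordinates.} We claim that $\fh_0$ fails to surject onto $\fd_i\oplus\fd_j$ for some $i\neq j$. The argument is that of Ribet's lemma \cite{Ri}. Suppose that all these projections are onto, and fix $i$. For each $j\neq i$, the ideal $\ker(\fh_0\rightarrow\fd_j)$ surjects onto $\fd_i$. The iterated bracket of these ideals lies in $\fd_i$, and it is all of $\fd_i$ because $\fd_i$ is perfect. Thus $\fh_0=\fd$, which is false.

Fix such a pair $i\neq j$. By Goursat's lemma, the codimension of the image of $\fh_0$ in $\fd_i\oplus\fd_j$ is the dimension of a nonzero common quotient of $\fd_i$ and $\fd_j$. This quotient is semisimple, so the codimension is at least $3$. Put
\[
J'=J\prod_{l\neq i,j}\Delta_l .
\]
Since $\fh+\fd=\fg$, the $\ell$-adic manifold $G/J'$ has dimension at least $3$.

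The finite $G$-set $G/J'G(M)$ defines a finite \'etale cover $Z_M\rightarrow C_i\times C_j$. It is geometrically connected because $J'\Delta=G$. For all but finitely many terms $a$ we have $G_a\subset J'G(M)$, so the projection $(a_i,a_j)$ lifts to $Z_M(K)$.

\medskip
\emph{Step 3: ramification at the corner.} Remove finitely many points from $C_i$ and $C_j$, so that the markings become finite \'etale maps onto open subsets $U_i,U_j$ of $\A^1$. We may then regard $Z_M$ as a cover of $U_i\times U_j$.

Let $c$ be one of the finitely many $\mathcal{F}$-points of $C_i\times C_j$ above $(1/x,1/y)$, and let $I_c\simeq\widehat{\Z}^2$ be its stabilizer in $I$. The group $I_c$ acts on the fiber $G/J'G(M)$ of $Z_M$ above $c$, through a continuous homomorphism $I_c\rightarrow G$ that does not depend on $M$. Its image has dimension at most $2$. Hence each $I_c$-orbit in $G/J'$ has measure zero for the $G$-invariant probability measure.

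For $z\in G/J'$, the measure of $I_cG(M)z$ is therefore a locally constant function of $z$ that decreases to zero as $M\rightarrow\infty$. By Dini's theorem the convergence is uniform. So, for large $M$ and every $c$, each $I_c$-orbit occupies a proportion less than $2\varepsilon^2/(9d^2)$ of the fiber above $c$.

An $I$-orbit meets the fiber above $c$ in at most one $I_c$-orbit. Thus the cover $Z_M\rightarrow U_i\times U_j$ satisfies \eqref{eq:hyp}. By Theorem \ref{siegel}, the points $(t_i(a_i),t_j(a_j))$ lie on finitely many curves, and hence so do the points $(a_i,a_j)$. This is impossible for a spread sequence.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Suppose that the $\varepsilon$-large points with $G_a$ not open are Zariski dense. Then we can choose a sequence of them with only finitely many terms in each proper closed subset of $X$. This sequence is spread, which contradicts Proposition \ref{spread}. This proves (2).

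We prove (1) by induction on $r$, the case $r=0$ being trivial. Suppose that there is an infinite sequence of $\varepsilon$-large points whose groups $G_a$ are pairwise non-conjugate. Only finitely many subgroups of $G$ contain a given open subgroup. So, by Proposition \ref{spread}, the sequence is not spread.

If the $i$-th coordinate takes one value infinitely often, restrict $\rho$ to the corresponding fiber of $X\rightarrow C_i$. This fiber is a product of $r-1$ marked curves, and its geometric Lie algebra $\bigoplus_{j\neq i}\fd_j$ is semisimple. The induction hypothesis gives a contradiction.

Otherwise, there is an irreducible curve $C\subset C_i\times C_j$ that contains the projections of infinitely many terms and dominates both factors. It has infinitely many $K$-points, so it is geometrically irreducible. After discarding finitely many terms we may replace it by its smooth locus, which we mark by $t_i$. Infinitely many terms are then $\varepsilon$-large points of
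\[
X'=C\times\prod_{l\neq i,j}C_l .
\]
The image of $\pi_1(C_{\Kb})$ has finite index in both $\pi_1(C_{i,\Kb})$ and $\pi_1(C_{j,\Kb})$. So the Lie algebra of its image in $G$ is a subalgebra of $\fd_i\oplus\fd_j$ that surjects onto both summands. Its radical maps to zero in each summand, so it is semisimple. The induction hypothesis therefore applies to the restriction of $\rho$ to $X'$, and again gives a contradiction. \qed

\end{document}
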